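\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\un}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Absolutely continuous spectrum of the Anderson Hamiltonian with white noise potential on $\R^2$ in a constant electric field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, for every non-zero constant electric field, the Anderson Hamiltonian with white noise potential on $\R^2$ almost surely has purely absolutely continuous spectrum equal to $\R$. There is no restriction on the energy, on the strength of the disorder or on the size of the field. The same operator on the line has purely singular spectrum for every field. The proof replaces the noise in a bounded region by an absorbing potential, and shows that this absorber can be carried to infinity with little effect on the local density of states.
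\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The purpose of this article is to determine the spectral type of the random Schr\"odinger operator
$$\cH:=-\Delta+\xi-Fx_1\;,\quad\text{on }\R^2\;,$$
where $\xi$ is a white noise and $F>0$. Up to an additive constant, a rotation and a dilation reduce any non-zero field and any non-zero strength of the noise to this case.

The operator has to be renormalised. Let $\xi_\eps:=\xi*\varrho_\eps$, where $\varrho_\eps$ is a smooth, even, compactly supported mollifier at scale $\eps$. Let $g$ be the convolution kernel of $(1-\Delta)^{-1}$, and set
$$\cH_\eps:=-\Delta+\xi_\eps+c_\eps-Fx_1\;,\qquad c_\eps:=\E[\xi_\eps(0)\,(g*\xi_\eps)(0)]\sim\tfrac1{2\pi}\log\eps^{-1}\;.$$
For $F=0$, the operator on $\R^2$ was constructed by Ugurcan~\cite{Ugu22}, by Ueki~\cite{Uek25}, and by Hsu and Labb\'e~\cite{HL26}, who also treat $\R^3$. The last two works prove that $\cH_\eps$ converges and that the spectrum of the limit is $\R$. They leave open the question that motivates the model: are the states localised or extended?

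On the line the answer is known. Without a field the spectrum is pure point, see~\cite{DL24}. A field produces purely absolutely continuous spectrum if the potential is regular enough~\cite{BCD83,CK03}, but this fails for white noise. Minami~\cite{Min92} proved that the spectrum is then pure point for small $F$ and purely singular continuous for large $F$. This transition was discovered for random point interactions by Delyon, Simon and Souillard~\cite{DSS85}, see also~\cite{FL22}. Regular potentials become transparent as the particle accelerates. White noise keeps scattering it in all directions, at every energy.

In the plane, a particle at $x_1=L$ has a mean free path of order $L^{1/2}$. It is thus expected to move diffusively, and the problem is not a perturbation of the free Stark operator. Dimension two is also critical for localisation: a recent preprint of OpenAI~\cite{OAI26b} shows that the Anderson model on $\mathbf Z^2$, with uniform potential and no field, has pure point spectrum at every disorder. On the basis of a self-consistent approximation, Kirkpatrick~\cite{Kir86} predicted that two-dimensional localisation does not survive any electric field. Our main result confirms this in a strong form.

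\begin{theorem}\label{Th:AC}
Let $F>0$. As $\eps\downarrow0$, $\cH_\eps$ converges in probability, in the strong resolvent sense, to a self-adjoint operator $\cH$ on $L^2(\R^2)$. Almost surely, the spectrum of $\cH$ is $\R$ and is purely absolutely continuous.
\end{theorem}

In particular, $\|\un_Oe^{-it\cH}f\|_{L^2}\to0$ as $|t|\to\infty$ for every $f\in L^2$ and every bounded set $O$. To our knowledge, even the existence of continuous spectrum was not known for this operator.

The quantitative input is that the local density of states, far in the direction of the field, is close to that of the Laplacian all the way down to the real axis. Let $G_z$ be the kernel of $(\cH-z)^{-1}$. We will see that its imaginary part is continuous.

\begin{theorem}\label{Th:Green}
Let $F>0$, $D>0$, and let $I$ be a bounded interval. There is $C>0$ such that for all $y\in\R^2$ with $y_1\ge C$,
$$\sup_{0<\upsilon\le1}\int_I\P\Big(\big|\Im G_{E+i\upsilon}(y,y)-\tfrac14\big|>Cy_1^{-1/600}\Big)\,dE\le Cy_1^{-D}\;.$$
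\end{theorem}

The closest earlier work concerns lattice models at weak disorder in dimensions $d\ge3$. OpenAI~\cite{OAI26a} obtained an interval of absolutely continuous spectrum, Yang and Yin~\cite{YY26} proved delocalisation and universality in finite volume, and Gao~\cite{Gao26} proposed a proof of quantum diffusion. We use none of their theorems, but we owe several ideas to this line of work. Trading absorption for randomness along a stochastic flow comes from random matrix theory~\cite{vSW19,DY24}. The role of the fourth moments of the Green function appears in~\cite{BDH25}. The idea of controlling them through the electrical network given by the Ward identity, and of monitoring the entrywise square of the Green function, is from~\cite{OAI26a}. It is implemented in continuous time in~\cite{YY26}, and the quadratic part of our identity~\eqref{Eq:Kron} has a lattice counterpart in~\cite{Gao26}.

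These works need the disorder to be weak everywhere. Here it is weak only for $x_1\gg1$. Along the line $x_1=0$ it is strong, every strip parallel to that line contains infinitely many atypical regions, and a diffusing wave visits these regions. We therefore use an argument that needs no information on the medium outside a disc. It has three steps.

Step (1) replaces the noise in a disc at distance $L$ by a complex potential, which we call an absorber. We control the Green function on the absorber, although the noise outside has been fully revealed. To do so we add an auxiliary damping, which we remove slowly while the edge of the absorber recedes. Each point spends only a logarithmic time in the edge, so errors do not accumulate. The estimates close thanks to a scalar quantity which is almost a supermartingale (Lemma~\ref{Lem:Psi}).

Step (2) moves the absorber. Two neighbouring absorbers can be obtained from the same larger one by revealing noise, so they give nearly the same Green function. The error is a negative power of $L$, hence summable along a geometric sequence of discs. This proves Theorem~\ref{Th:Green}.

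Step (3) excludes singular spectrum. On the lattice one would use rank one perturbations, as in~\cite{JL00}. We use instead unique continuation and a transversality argument in the spirit of~\cite{Uhl76}.

Section~\ref{Sec:Op} constructs the operators. Sections~\ref{Sec:Abs} and~\ref{Sec:Flow} carry out Steps (1) and (2), and Section~\ref{Sec:Type} carries out Step (3). We make no claim about $F=0$, nor about $\R^3$, where the renormalised diagonal of the Green function is not expected to be a function.

\subsubsection*{Notations}

We write $B(x,r)$ for a disc and $\cC^s$ for the H\"older--Besov spaces, and we fix $\kappa\in(0,1/100)$. For a kernel $G$ we set $G_x:=G(x,\cdot)$. Integrals with no indicated measure are Lebesgue integrals. The constant $C$ may change from line to line, and $X\lesssim Y$ means $X\le CY$.

\section{The operator and its Green function}\label{Sec:Op}

\subsection{Partially revealed noise}

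A \emph{profile} is a $1$-Lipschitz function $a:\R^2\to[0,1]$ with compact support in $\{x_1>0\}$. Let $W$ be a white noise on $[0,1]\times\R^2$ and set
$$\langle\xi_a,\varphi\rangle:=\int\un_{\{s>a(x)\}}\varphi(x)\,W(ds,dx)\;.$$
We take $\xi=\xi_0$, so that $a(x)$ is the variance that remains hidden at $x$. A \emph{flow} is a deterministic family of profiles $a_t$ which is non-increasing and Lipschitz in $t$. We write $\alpha_t:=-\partial_ta_t$. The increments $d\xi_t$ of $\xi_{a_t}$ form a martingale measure with intensity $\alpha_t(u)\,du\,dt$, in the filtration generated by $W$ on $\{s>a_t(x)\}$.

We use the exponential transform of Hairer and Labb\'e~\cite{HL15}. Set
$$\xi_{a,\eps}:=\xi_a*\varrho_\eps\;,\quad Y_{a,\eps}:=g*\xi_{a,\eps}\;,\quad c_{a,\eps}:=\E[\xi_{a,\eps}Y_{a,\eps}]\;,\quad Z_{a,\eps}:=Y_{a,\eps}-|\nabla Y_{a,\eps}|^2+c_{a,\eps}\;.$$
Dropping the indices on the right, we have
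\begin{equation}\label{Eq:Transform}
(-\Delta+\xi_{a,\eps}+c_{a,\eps})(e^{-Y}w)=e^{-Y}(-\Delta w+2\nabla Y\cdot\nabla w+Zw)\;.
\end{equation}

\begin{lemma}\label{Lem:Noise}
The pair $(Y_{a,\eps},Z_{a,\eps})$ converges in probability, locally in $\cC^{1-\kappa}\times\cC^{-\kappa}$, to a limit $(Y_a,Z_a)$. Every moment of
$$N_a(x):=\exp\big(\|Y_a\|_{\cC^{1-\kappa}(B(x,4))}\big)\big(1+\|Z_a\|_{\cC^{-\kappa}(B(x,4))}\big)$$
is bounded uniformly in $a$ and $x$. Along a flow, the convergence and the moment bounds hold with a supremum over $t$, and the limit is continuous in $t$. If the support of $a$ goes to infinity, then $(Y_a,Z_a)\to(Y_0,Z_0)$ locally, in probability.
\end{lemma}

\begin{proof}
For $a=0$ this is the standard Wiener chaos estimate of~\cite{HL15}, together with Fernique's theorem. In general, the identity $\frac12\Delta Y^2=|\nabla Y|^2+Y^2-Y\xi_{a,\eps}$ gives
$$Z=Y-\big(|\nabla Y|^2-\E|\nabla Y|^2\big)+(1-\tfrac12\Delta)\big[(g*\varrho_\eps)^2*(1-a)\big]\;.$$
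The last term converges uniformly and depends continuously on $a$, because $(g*\varrho_\eps)^2\to g^2$ in $W^{1,1}$. The first two terms are the conditional expectations, given the revealed part of $W$, of their values for $a=0$. Jensen's and Doob's inequalities and martingale convergence give the claims. Continuity in $t$ holds because the filtration is Brownian.
\end{proof}

\subsection{The self-adjoint operator}

Write $Y=Y_a$, $Z=Z_a$ and $Du:=e^{-Y}\nabla(e^Yu)$. Let $V$ be complex and locally bounded. We say that $(\cL_a+V)u=f$ in an open set $O$ if $e^Yu\in H^1_{\rm loc}(O)$ and
$$\int Du\cdot D\varphi+\langle Z,u\varphi\rangle+\int Vu\varphi=\int f\varphi$$
whenever $e^Y\varphi\in H^1$ has compact support in $O$. To define the second term, write locally $e^{-2Y}Z=\operatorname{div}\mathbf b+b_0$, with $\mathbf b$ and $b_0$ bounded by $CN_a^C$, and integrate by parts. Testing with a cutoff of $\bar u$ gives
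\begin{equation}\label{Eq:Cacc}
\|Du\|_{L^2(B(x,1))}\lesssim\big(N_a(x)^C+\|V\|_{L^\infty(B(x,2))}^{1/2}\big)\|u\|_{L^2(B(x,2))}+\|f\|_{L^2(B(x,2))}\;.
\end{equation}
For two solutions $u,u'$ with sources $f,f'$, and $\chi\in C_c^\infty(O)$, we also have
\begin{equation}\label{Eq:GreenFormula}
\int\chi(fu'-uf')=\int\nabla\chi\cdot(u'Du-uDu')\;.
\end{equation}
By~\eqref{Eq:Transform}, both formulas apply to the mollified equation as well.

\begin{proposition}\label{Prop:SA}
The operator $\cH_a:=\cL_a-Fx_1$, defined on those $u\in L^2$ whose image is in $L^2$, is almost surely self-adjoint. It is the strong resolvent limit in probability of $\cH_{a,\eps}:=-\Delta+\xi_{a,\eps}+c_{a,\eps}-Fx_1$.
\end{proposition}

\begin{proof}
By Lemma~\ref{Lem:Noise}, almost surely $N_a(x)^C=O(|x|^{1/2})$ at infinity. Apply~\eqref{Eq:GreenFormula} with a cutoff at scale $r$. By~\eqref{Eq:Cacc} the right-hand side is $O(r^{-1/2})$, so $\cH_a$ is symmetric.

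The operators $\cH_{a,\eps}$ are essentially self-adjoint~\cite{FL74}. Work along a subsequence on which Lemma~\ref{Lem:Noise} holds almost surely. For $z\notin\R$, the functions $u_\eps:=(\cH_{a,\eps}-z)^{-1}f$ are bounded in $L^2$. By~\eqref{Eq:Cacc} and Rellich's theorem, every weak limit point $u$ solves $(\cH_a-z)u=f$. Thus $\cH_a-z$ is onto for all $z\notin\R$, and $\cH_a$ is self-adjoint. The limit point is unique, so the resolvents converge weakly, and hence strongly.
\end{proof}

We set $\cH:=\cH_0$. The same argument, with the Cameron--Martin theorem, shows that for every fixed real $v\in L^\infty$ with compact support,
\begin{equation}\label{Eq:Shift}
\cH(\xi+v)=\cH(\xi)+v\quad\text{almost surely.}
\end{equation}

\subsection{The Green function and its evolution}

The hidden part of the noise will be replaced by the potential $-am$, where
$$m(x):=\frac i4-\frac1{4\pi}\log(Fx_1)\;.$$
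Given a disc $B$, a number $\eta\ge0$ and $z=E+i\upsilon$ with $\upsilon>0$, set
$$G=G[a,\eta]:=(\cH_a-am-i\eta\un_B-z)^{-1}\;,\qquad\beta:=\tfrac14a+\eta\un_B+\upsilon\;.$$
Thus $G=(\cL_a+V)^{-1}$ for a potential $V$ with $\Im V=-\beta$.

\begin{lemma}\label{Lem:Kernel}
The operator $G$ has a symmetric kernel $G(x,y)=g(x-y)+Q(x,y)$. Both $Q$ and $x\mapsto G_x\in L^2(\R^2)$ are locally $\frac12$-H\"older. Let $O$ be open, and let $O'$ be bounded with $B(x,4)\subset O$ for all $x\in O'$. Then
\begin{equation}\label{Eq:Apriori}
\sup_{x\in O'}\|G_x\|_{L^2(O)}+\|Q\|_{\cC^{1/2}(O'\times O')}\lesssim\Big(\sup_{x\in O'}\big(N_a(x)+\|V\|_{L^\infty(B(x,4))}\big)+\|\un_OG\un_O\|\Big)^C\;.
\end{equation}
The mollified versions of $Q$ and of $G_x\in L^2$ converge locally uniformly in probability. If $\eta=0$ and the support of $a$ goes to infinity, then $Q$ converges locally uniformly in probability to its value for $a=0$.
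\end{lemma}

\begin{proof}
We argue for $\eps>0$, with constants independent of $\eps$. If $u=Gf$, then $w=e^Yu$ satisfies
$$(1-\Delta)w=e^Yf-2\nabla Y\cdot\nabla w-(Z+V-1)w\;.$$
By the usual product estimates, the last two terms map $W^{9/8,3/2}$ into $W^{-2\kappa,3/2}$ locally, with norm polynomial in $N_a$ and $\|V\|_\infty$. The interior estimate for $1-\Delta$, followed by interpolation and absorption on nested discs, therefore bounds $w$ locally in $W^{5/4,3/2}$ by the local norms of $w$ in $L^2$ and of $e^Yf$ in $W^{-3/4,3/2}$. The constant is again polynomial. Using the equation once more, $w$ differs locally from the convolution of $g$ with a cutoff of $e^Yf$ by an element of $W^{2-2\kappa,3/2}\subset\cC^{1/2}$.

For $f\in L^2(O)$ this is a $\cC^{1/2}$ bound on $Gf$, and duality gives the claims on $G_x$. The Dirac mass at $y$ belongs to $W^{-3/4,3/2}$, so we also obtain a $\cC^{1/2}$ bound on $G_y-e^{Y(y)-Y}g(\cdot-y)$. Since $(e^{Y(y)-Y}-1)g(\cdot-y)\in\cC^{1/2}$ and $Q$ is symmetric, \eqref{Eq:Apriori} follows.

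These bounds give compactness. The limits are identified as in Proposition~\ref{Prop:SA}, both as $\eps\downarrow0$ and as the support of $a$ goes to infinity.
\end{proof}

We will constantly use the notations
$$T(x,y):=|G(x,y)|^2\;,\quad K(x,y):=G(x,y)^2\;,\quad q(x):=\Im Q(x,x)\;,\quad R(x):=Q(x,x)-m(x)\;.$$
Note that $\Im R=q-\frac14$. The Ward identity $\Im G=G^*\beta G$ gives
\begin{equation}\label{Eq:Ward}
\int T(x,y)\beta(y)\,dy=q(x)\;,\qquad\|\beta^{1/2}G\beta^{1/2}\|\le1\;.
\end{equation}

\begin{proposition}\label{Prop:Ito}
Let $a_t$ be a flow and let $\eta_t\ge0$ be deterministic and Lipschitz. Then $G=G[a_t,\eta_t]$ satisfies
\begin{equation}\label{Eq:SDE}
dG(x,y)=-\int G(x,u)G(u,y)\,d\xi_t(u)+(GvG)(x,y)\,dt\;,\qquad v:=\alpha R+i\dot\eta\un_B\;.
\end{equation}
This holds for fixed $x,y$, with $dQ$ on the left if $x=y$, and also in $L^2(dy)$. The process $Q$ is continuous in $t$ for the locally uniform topology.
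\end{proposition}

\begin{proof}
Apply It\^o's formula to the mollified resolvent, and write $\varrho^w:=\varrho_\eps(\cdot-w)$. We have $\partial_tc_{a_t,\eps}=\int\alpha(w)\varrho^w(g*\varrho^w)\,dw$. The It\^o correction and the variation of $c_{a_t,\eps}$ therefore add up to
$$\iiint\alpha(w)\varrho^w(u)\varrho^w(u')\,G(x,u)\Big[Q(u,u')G(u',y)+g(u-u')\big(G(u',y)-G(u,y)\big)\Big]\,du\,du'\,dw\;.$$
By Lemma~\ref{Lem:Kernel}, the second term is $O(\eps^{1/2}|\log\eps|)$ and the first converges to $\int G(x,w)\alpha(w)Q(w,w)G(w,y)\,dw$. The remaining drift is $G(-\alpha m+i\dot\eta\un_B)G$. After stopping when the local norms of the enhanced noise become large, the stochastic integrals converge by It\^o's isometry. Continuity in $t$ follows from Lemma~\ref{Lem:Noise} and the compactness argument above.
\end{proof}

\section{Estimates in an absorbing medium}\label{Sec:Abs}

Throughout this section and the next, $L$ is large and
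$$k:=L^{1/2}\;,\quad\theta:=k^{-1/100}\;,\quad\ell:=k\log^2k\;,\quad B_r:=B\big((L,0),rL\big)\;,\quad B:=B_{0.8}\;.$$
We assume that $E\in I$, $\upsilon\in(0,1]$ and $\eta\le\theta^{-1}$. All estimates are uniform in $E$, in $\upsilon$ and in the profiles. An event is \emph{overwhelming} if its complement has probability $O(k^{-D})$ for every $D$. We write $X\prec Y$ if $\{X\le k^cY\}$ is overwhelming for every $c>0$.

The singularity of $G$ will be bounded by
$$n(x):=C_0\big|\log|x|\big|\,\un_{\{|x|\le k^{-1/2}\}}\;,\qquad\text{which satisfies}\quad\int n^j\prec k^{-1}\quad(j\ge1)\;,$$
for a suitable constant $C_0$.

\subsection{Inside the absorber}

We call $x$ \emph{deep} if $B(x,k^{3/2})\subset B\cap\{a=1\}$. The next lemma holds for every realisation of the noise.

\begin{lemma}\label{Lem:Deep}
Let $x$ be deep.
\begin{enumerate}
\item We have $|R(x)|\lesssim k^{-1}$, and $|G(x,y)|\le n(x-y)+Ck^{-1/4}(1+q(y))^{1/2}$ for all $y\in\R^2$.
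\item We have $\int_{B(x,\ell)^c}T_x\beta\lesssim k^{-3}$ and $\int_{B(x,\ell)}T_x^2\prec k^{-2}$. If $k^{0.9}\le|x-y|\le10k^{0.9}$, then $T(x,y)\gtrsim k^{-1.9}$.
\item The operator with kernel $K$, restricted to the set of deep points, has norm $\prec k^{-1}$ on $L^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Near $x$ the operator is $-\Delta-U-i\beta_0$, where $U(u):=Fu_1+E+\Re m(u)$ and $\beta_0:=\frac14+\eta+\upsilon$. Let $\bar U$ be the tangent affine function of $U$ at $x$. Its slope is $F'=F+O(k^{-2})$, and $|U-\bar U|\prec k^{-2}$ on $B(x,4\ell)$. Let $M:=(-\Delta-\bar U-i\beta_0)^{-1}$. For $r:=|x-y|\le4\ell$, the explicit Stark propagator~\cite{AH77} gives
$$M(x,y)=\frac1{4\pi}\int_0^\infty e^{ir^2/(4t)+i\nu^2t}A(t)\,\frac{dt}t\;,\qquad A(t):=e^{-\beta_0t-iF'^2t^3/12}\;,$$
where $\nu:=\bar U(\frac{x+y}2)^{1/2}\asymp k$. The substitution $t=re^s/(2\nu)$ turns the phase into $\nu r\cosh s$. All the derivatives $(t\partial_t)^jA$ are bounded uniformly in $\beta_0\ge\frac14$. For $\nu r\ge1$, stationary phase yields
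\begin{equation}\label{Eq:M}
M(x,y)=\frac{e^{i\nu r+i\pi/4}}{\sqrt{8\pi\nu r}}\,A\Big(\frac r{2\nu}\Big)+O\big((kr)^{-3/2}\big)\;.
\end{equation}
If the cubic term in $A$ is removed, the integral is the free resolvent kernel at energy $\nu^2+i\beta_0$. The error so made is $O(1)$, and it is $O(k^{-2})$ at $r=0$ by an integration by parts. Hence $|M|\lesssim1+|\log\nu r|$ for $\nu r\le1$, and the value of $M-g$ at $(x,x)$ is
$$-\tfrac1{4\pi}\log(-\nu^2-i\beta_0)+O(k^{-2})=m(x)+O(k^{-1})\;.$$

Let $\chi$ be a cutoff at scale $\ell$, equal to $1$ on $B(x,2\ell)$ and supported in $B(x,3\ell)$. We have $\|\chi M_x\|_{L^2}\lesssim1$. On the annulus $\ell\le r\le4\ell$ we have $|M|\lesssim k^{-3}$, so Caccioppoli's inequality gives $\|[\Delta,\chi]M_x\|_{L^2}\prec k^{-2}$. Consequently $G_x=\chi M_x-Gh$, where $h$ is supported in $B(x,3\ell)$ and $\|h\|_{L^2}\prec k^{-2}$. Since $\beta\ge\frac14$ there, \eqref{Eq:Ward} gives
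\begin{equation}\label{Eq:GM}
\|\beta^{1/2}(G_x-\chi M_x)\|_{L^2}\prec k^{-2}\;,\qquad|G(x,y)-\chi(y)M(x,y)|\prec k^{-2}q(y)^{1/2}\;.
\end{equation}
On the diagonal this shows that $q(x)\lesssim1$, and the same proof gives $q\lesssim1$ on $B(x,\ell)$. Items 1 and 2 follow from~\eqref{Eq:M} and~\eqref{Eq:GM}.

For item 3, replace $\bar U$ by $U$ and $F'$ by $F$ in the leading term of~\eqref{Eq:M}. For $r\le\ell$ the relative error is $\prec k^{-2}$, and the result is symmetric in $x,y$. By Schur's test, the regions $r\lesssim k^{-1}$ and $r\gtrsim\ell$ and all the error terms contribute $\prec k^{-1}$ to the norm of $K$. Decompose the square of the leading term dyadically in $r$, and localise each piece to squares whose side is a small multiple of $r$. After rescaling, we get $r^2(kr)^{-1}$ times an oscillatory integral operator with large parameter $kr$ and uniformly smooth phase and amplitude. The phase is a small perturbation of a multiple of $|x-y|$, so its mixed derivative orthogonal to $x-y$ is bounded away from zero. H\"ormander's $L^2$ estimate~\cite[Ch.~IX, \S1]{Ste93} in this one variable gains a factor $(kr)^{-1/2}$. The sum of $r^{1/2}k^{-3/2}$ over dyadic $r\le\ell$ is $\prec k^{-1}$.
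\end{proof}

\subsection{Strong damping}

We first record how stochastic integrals will be bounded uniformly in space. Let $\mathcal M_t(\zeta)$ be continuous martingales started at $0$, indexed by $\zeta$ in a disc of radius at most $L$ or in a product of two such discs. Suppose that the bracket of $\mathcal M(\zeta)-\mathcal M(\zeta')$ is at most $k^C|\zeta-\zeta'|^c$ for some $c>0$. Then, for deterministic $\sigma\ge k^{-C}$,
\begin{equation}\label{Eq:BDG}
\sup_\zeta\langle\mathcal M(\zeta)\rangle_\infty\prec\sigma^2\quad\Longrightarrow\quad\sup_{t,\zeta}|\mathcal M_t(\zeta)|\prec\sigma\;.
\end{equation}
Indeed, stopping and the Burkholder--Davis--Gundy inequality give the bound on a net of polynomial cardinality, and Kolmogorov's criterion extends it to all $\zeta$.

In our applications the points lie in $B_{0.6}$ and $\eta\ge k^{-C}$, so that $\|\un_BG\un_B\|\le k^C$. We always stop when $\sup_BN_{a_t}$ reaches $k$, which with overwhelming probability never happens. The condition on the differences then follows from~\eqref{Eq:Apriori} and from the H\"older continuity of $x\mapsto g(\cdot-x)$ in every $L^p$ with $p<\infty$.

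\begin{lemma}\label{Lem:Start}
Let $a$ be supported in $B_{0.3}$ and let $\eta=\theta^{-1}$. With overwhelming probability, for all $x\in B_{0.3}$ and $y\in\R^2$,
\begin{equation}\label{Eq:Start}
|R(x)|\lesssim k^{-1/5}\;,\qquad|G(x,y)|\le n(x-y)+Ck^{-1/5}(1+q(y))^{1/2}\;.
\end{equation}
\end{lemma}

\begin{proof}
Choose profiles $a_1'\le a_0'$ such that $a_0'=1$ on $B_{0.7}$, $a_1'=a$ on $B_{0.5}$, and $a_1'=a_0'$ outside $B_{0.6}$. Interpolate linearly between them. This is a flow with $\alpha\le\un_{B_{0.6}}$, and we denote its Green function by $G'$. At time $0$ every point of $B_{0.6}$ is deep.

Stop when the kernel has moved by $k^{-1/5}$ in the supremum norm on $B_{0.6}\times B_{0.6}$. Until then $|R'|\lesssim k^{-1/5}$ on $B_{0.6}$, and $\int_BT'_x\lesssim\theta$ by~\eqref{Eq:Ward}. The drift in~\eqref{Eq:SDE} is thus $O(k^{-1/5}\theta)$. The rate of the bracket is
$$\int\alpha T'_xT'_y\lesssim\int n^4+k^{-2/5}\theta\lesssim k^{-2/5}\theta\;.$$
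By~\eqref{Eq:BDG}, the stopping does not occur, with overwhelming probability. Hence~\eqref{Eq:Start} holds for $G'$ at time $1$ and for $x,y\in B_{0.6}$.

At time $1$ the equations for $G$ and $G'$ agree in $B_{0.5}$. Let $\chi$ be equal to $1$ on $B_{0.4}$ and supported in $B_{0.49}$, with $|\nabla\chi|\lesssim L^{-1}$ and $\nabla\chi=0$ on $B(y,5)$. Apply~\eqref{Eq:GreenFormula} and~\eqref{Eq:Cacc} to the mollified Green functions, with $N_a\prec1$ and $|V|\lesssim k^2$, and let $\eps\downarrow0$. This gives
$$|G(x,y)-\chi(y)G'(x,y)|\lesssim\frac kL\|G'_x\|_{L^2(B)}\|G_y\|_{L^2(B)}\lesssim k^{-1}q(y)^{1/2}\;.$$
Taking $y=x$ gives $q(x)\lesssim1$ and the first bound. The second bound follows for all $y$.
\end{proof}

\section{Moving the absorber}\label{Sec:Flow}

Fix $D'>0$ and set $\eta_*:=k^{-D'}$. An \emph{absorber} is a $\frac12$-Lipschitz profile $\bar a$ supported in $B_{0.1}$ and equal to $1$ on some disc of radius $L/100$, which we call its core. The following estimate is the heart of the article.

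\begin{proposition}\label{Prop:Move}
For any two absorbers $\bar a,\bar a'$ and any fixed $y\in\R^2$, uniformly in these data,
$$\Big|\log\frac{1+q[\bar a,\eta_*](y)}{1+q[\bar a',\eta_*](y)}\Big|\prec\theta^{1/2}\;.$$
\end{proposition}

Subsections~\ref{Sub:Flow} to~\ref{Sub:Close} prove this proposition. Theorem~\ref{Th:Green} is deduced from it in Subsection~\ref{Sub:Green}.

\subsection{The flow and the electrical network}\label{Sub:Flow}

Set $t_*:=\log(1+1/\eta_*)$ and $t_1:=\theta^{-3/2}\log(1/(\theta\eta_*))$, together with
$$\phi(s):=1\wedge\big((1+\eta_*)e^{-s}-\eta_*\big)_+\;,\qquad\tau(x):=t_1\Big(1\wedge\Big(2-\frac{10|x-(L,0)|}L\Big)\Big)\;.$$
The function $\phi$ equals $1$ for $s\le0$ and vanishes for $s\ge t_*$. For $0\le t\le t_1+t_*$ define
$$a_t:=\bar a+(1-\bar a)\,\phi(t-\tau)\;,\qquad\eta_t:=\eta_*\vee\theta^{-1}e^{-\theta^{3/2}t}\;.$$
Until time $t_1$, a disc shrinks from $B_{0.2}$ to $B_{0.1}$ while the damping falls to $\eta_*$. The profile $a_{t_1}$ does not depend on $\bar a$. During the remaining time $t_*=O(\log k)$, the profile decreases to $\bar a$.

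We will control $G$ on the disc $S_t$, with the weight $b_t$, where
$$S_t:=\{\tau\ge\lfloor t\rfloor-t_*\}\;,\qquad b_t:=(a_{\lfloor t\rfloor}+\eta_*)\un_{S_t}\;.$$
Both are non-increasing in $t$, and $B_{0.1}\subset S_t\subset B_{0.3}$. Since $\alpha_t\le a_t+\eta_*$, we have
\begin{equation}\label{Eq:Weights}
\alpha_t\le b_t\lesssim1\wedge\beta_t\;.
\end{equation}
Set $s(t):=(t-t_*-2)_+$. Because $|\nabla\tau|\le k^{-1.9}$, the flow has a short memory:
\begin{equation}\label{Eq:Memory}
\text{if }s(t)>0\text{, every point within distance }2\ell\text{ of }S_t\text{ is deep at time }s(t)\;.
\end{equation}

We now describe the network, at a fixed time. The absorption that remains to be traded for noise is $p:=\frac14(a_t-\bar a)$. It is supported in $S_t$, and $\dot p=-\alpha/4$. Let $\mu$ be the measure on $\R^2\times\{0,1\}$ with density $p$ on layer $1$ and $\beta-p$ on layer $0$. Kernels are extended to this space by ignoring the layers. By~\eqref{Eq:Ward}, the operator $\cG h(u):=\int G(u,w)h(w)\,d\mu(w)$ satisfies
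\begin{equation}\label{Eq:WardMu}
\|\cG h\|_{L^2(\mu)}\le\|h\|_{L^2(\mu)}\;,\qquad|\cG h(u)|^2\le q(u)\|h\|^2_{L^2(\mu)}\;.
\end{equation}

A \emph{voltage} is a real function $f\in L^2(\mu)$ which vanishes on layer $0$. When $w\in\R^2$, $f(w)$ denotes its value on layer $1$. Its energy is
$$\cD(f):=\tfrac12\iint T(u,w)\big(f(u)-f(w)\big)^2d\mu\,d\mu=\tfrac12\|[f,\cG]\|_{\rm HS}^2=\int pqf^2-\langle pf,T(pf)\rangle\;.$$
Set $\omega:=p/q$ and $P:=\omega^{1/2}T\omega^{1/2}$, as an operator on $L^2$. Schur's test with the function $(pq)^{1/2}$ gives $\|P\|\le\sup p/\beta\le1-\eta_*$. For a real function $r$, define
$$X(r):=\sup_f\Big(2\int rf\,d\mu-\cD(f)\Big)=\big\langle\omega^{1/2}r,(1-P)^{-1}\omega^{1/2}r\big\rangle\;.$$
Finally set
$$\Phi(x,x'):=\big\langle\omega^{1/2}T_x,(1-P)^{-1}\omega^{1/2}T_{x'}\big\rangle=(T\omega T+T\omega T\omega T+\cdots)(x,x')\;.$$
This kernel is positive semi-definite and has non-negative entries. The voltage that achieves $X(T_x)=\Phi(x,x)$ is $f=(T_x+\Phi_x)/q$. It satisfies
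\begin{equation}\label{Eq:EL}
j(w):=\int T(w,u)\big(f(w)-f(u)\big)d\mu(u)=T_x(w)\;,\qquad\cD(f)=\int T_xf\,d\mu=\Phi(x,x)\;.
\end{equation}

Fix $y$ and set $\Gamma:=1+q(y)$. Write $\|K\|_b$ for the operator norm of $b^{1/2}Kb^{1/2}$. We stop the flow as soon as one of the following bounds, required for all $x,x'\in S_t$, is saturated or fails:
\begin{equation}\label{Eq:Boot}
\begin{gathered}
|R(x)|\le\theta\;,\qquad|G(x,x')|\le n(x-x')+\theta\;,\qquad\Phi(x,x)\le\theta^2\;,\\
\|K\|_{b_t}\le\theta^{1/2}\;,\qquad|G(x,y)|\le n(x-y)+(\theta\Gamma)^{1/2}\;.
\end{gathered}
\end{equation}
The suprema involved are continuous in $t$, apart from downward jumps at integer times. It therefore suffices to improve all five bounds up to the stopping time. Until the end of Subsection~\ref{Sub:Close}, we only consider such times. On $S_t$ we then have
$$q=\tfrac14+O(\theta)\;,\qquad\Phi(x,x')\le\theta^2\;,$$
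and the drift in~\eqref{Eq:SDE} satisfies $|v|\lesssim\theta\beta$ everywhere. From $T\le2n^2+2\theta^2$ and the two bounds in~\eqref{Eq:WardMu}, we obtain for $x\in S_t$ and $h\in L^2(\mu)$
\begin{equation}\label{Eq:Key}
\int\alpha(u)\big(T(x,u)+\theta^2\big)|\cG h(u)|^2\,du\lesssim\theta^2\|h\|_{L^2(\mu)}^2\;.
\end{equation}

\begin{lemma}\label{Lem:Init}
With overwhelming probability the stopping time is positive, and the following holds for all $t$ up to the stopping time. At time $s(t)$, the bounds~\eqref{Eq:Start} hold for $x\in S_t$ and any second point, $\Phi(x,x)\le\theta^3$ for $x\in S_t$, and $\|K\|_{b_t}\lesssim\theta$.
\end{lemma}

\begin{proof}
At time $0$ we apply Lemma~\ref{Lem:Start}. Since $\int_BT_x\lesssim\theta$ for $x\in S_0$, Schur's test gives $\|K\|_{b_0}+\|P\|\lesssim\theta$. Hence $\Phi(x,x)\lesssim\int_{S_0}T_x^2\lesssim k^{-2/5}$. In particular~\eqref{Eq:Boot} holds strictly at time $0$.

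If $s(t)>0$, then~\eqref{Eq:Memory} and Lemma~\ref{Lem:Deep} give everything except the bound on $\Phi$. Let $f$ be the optimal voltage for $x$, and let $d:=k^{0.9}$. Consider a disc $\Delta_0$ of radius $d$ that meets $B(x,\ell)$. If it lies in the core, then $f=0$ $\mu$-almost everywhere on it. Otherwise, join it along a segment to the centre of the core by discs $\Delta_0,\ldots,\Delta_N$ of radius $d$. Take consecutive centres at a distance between $3d$ and $4d$, so that $N\lesssim L/d$. All these discs consist of deep points.

Let $\mu'\le\mu$ have density $p$ on layer $1$ and $\bar a/4$ on layer $0$. Its total density on the discs is $\frac14$. Let $u_i$ be independent points, distributed on $\Delta_i$ proportionally to $\mu'$. Then $f(u_N)=0$. By the Cauchy--Schwarz inequality and the bound $T\gtrsim(kd)^{-1}$ of Lemma~\ref{Lem:Deep},
$$d^{-2}\int_{\Delta_0}f^2d\mu\lesssim N\sum_{i<N}\E\big(f(u_i)-f(u_{i+1})\big)^2\lesssim\frac Ld\,\frac{kd}{d^4}\,\cD(f)=k^{-0.6}\cD(f)\;,$$
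where the expectation concerns only the $u_i$. Summing over a covering gives $\int_{B(x,\ell)}f^2d\mu\prec k^{1.4}\cD(f)$. Outside $B(x,\ell)$ we have $f\lesssim1$ by~\eqref{Eq:Boot}. Thus~\eqref{Eq:EL} and Lemma~\ref{Lem:Deep} give
$$\cD(f)\prec k^{-0.3}\cD(f)^{1/2}+k^{-3}\;,$$
and $\Phi(x,x)\prec k^{-0.6}$.
\end{proof}

\subsection{An approximate supermartingale}

The fluctuations of $G$ are governed by $J(x):=\int\alpha T_x^2$. The drift of $\Phi(x,x)$ contains $-J(x)$, but also a positive It\^o term of the same order. We compensate for it by setting
$$\Lambda(x):=4\int pT_x^2\;,\qquad\Psi(x):=3\Phi(x,x)-2\Lambda(x)\;.$$
Since $\Lambda(x)\le(1+C\theta)\Phi(x,x)$, we have $\frac12\Phi(x,x)\le\Psi(x)\le3\Phi(x,x)$.

\begin{lemma}\label{Lem:Psi}
For $x\in S_t$, the drift of $\Psi(x)$ is at most $-J(x)+C\theta^3$. The bracket of its martingale part grows at rate $O(\theta^6)$.
\end{lemma}

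\begin{proof}
It\^o's formula applies term by term to the series for $\Phi$, which converges geometrically. Let $f$ be the optimal voltage. Since $f\lesssim\theta^2+n(x-\cdot)^2$, we have
\begin{equation}\label{Eq:fBounds}
\int(f^2+T_x^2)\,T_x\,p\lesssim\theta^4\;,\qquad\int\alpha T_x(f+T_x)\lesssim\theta^2\;.
\end{equation}
By~\eqref{Eq:SDE},
$$dT=\int\partial_uT\,d\xi_t(u)+\big(T\alpha T+2\Re(\bar G\circ GvG)\big)dt\;,$$
where $\circ$ is the pointwise product of kernels and
$$\partial_uT(w,w'):=-2\Re\big(G(w,u)G(u,w')\bar G(w,w')\big)\;.$$
Introduce the functions
$$r_u(w):=\partial_uT(x,w)\;,\qquad r_u'(w):=-\int\partial_uT(w,w')\big(f(w)-f(w')\big)d\mu(w')\;.$$
Their sum is the coefficient of $d\xi_t(u)$ in $T_x-j$, when $f$ is held fixed. It\^o's formula for the supremum of a quadratic functional therefore reads
\begin{equation}\label{Eq:dPhi}
d\Phi(x,x)=d\Big(2\int T_xf\,d\mu-\cD(f)\Big)\Big|_{f\text{ fixed}}+\int\alpha(u)X(r_u+r_u')\,du\,dt\;.
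\end{equation}

\emph{The drift at fixed $f$.} Set $e(w):=\int T(w,u)(f(w)-f(u))^2d\mu(u)$ on both layers, so that $\int e\,d\mu=2\cD(f)\le2\theta^2$. Expanding the square around $f(w)$ gives
$$\tfrac12\iint T(w,u)T(w,u')\big(f(u)-f(u')\big)^2d\mu\,d\mu=q(w)e(w)-j(w)^2\;.$$
Hence the terms $T\alpha T$ and $\dot p=-\alpha/4$ contribute
\begin{equation}\label{Eq:Kron}
\int\alpha\Big[j^2-2T_xj+(q-\tfrac14)(2T_xf-e)\Big]\;,
\end{equation}
with $f$, $j$ and $e$ evaluated on layer $1$. The function $c\mapsto\int T(w,u)(c-f(u))^2d\mu(u)$ exceeds its minimum by $j(w)^2/q(w)$ at $c=f(w)$. Since $j=T_x$, the value of $e$ on layer $1$ exceeds its value on layer $0$ by at most $T_x^2/q$. With~\eqref{Eq:Weights} and~\eqref{Eq:fBounds}, this gives $\int\alpha e\lesssim\theta^2$. Thus~\eqref{Eq:Kron} equals $-J(x)+O(\theta^3)$.

We turn to the terms that contain $v$. Set $\tilde v:=v/\beta=O(\theta)$. Then
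$$[f,\cG\tilde v\cG]=[f,\cG]\tilde v\cG+\cG\tilde v[f,\cG]\;,$$
so these terms change $\cD(f)$ at rate $O(\theta\cD(f))$. They change $\int T_xf\,d\mu$ at a rate bounded by $C\theta\|fG_x\|_{L^2(\mu)}\lesssim\theta^3$. Finally, the density of $\mu$ on layer $0$ varies at relative rate at most $\theta^{3/2}$. The total drift at fixed $f$ is therefore $-J(x)+O(\theta^3)$.

\emph{The term $r'$.} We have $|r_u'(w)|\le2|G(w,u)|\,|\cG h_w(u)|$, where $h_w:=(f(w)-f)\bar G_w$ has squared norm $e(w)$. For any $r$,
$$X(r)=\int\omega r^2+\langle\omega r,(T+\Phi)\omega r\rangle\;.$$
Suppose that $|r|\le|G_u|Z'$ for some function $Z'\ge0$. Then
$$2|r(w)r(w')|\le Z'(w)^2T_u(w')+Z'(w')^2T_u(w)\;.$$
Since $T+\Phi$ has non-negative entries and $(T+\Phi)\omega T=\Phi$, we get $X(r)\le\int\omega Z'^2(T_u+\Phi_u)$. Applying this to $r_u'$ and using~\eqref{Eq:Key},
\begin{equation}\label{Eq:rprime}
\int\alpha(u)X(r_u')\,du\lesssim\theta^2\int pe\lesssim\theta^4\;.
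\end{equation}

\emph{The term $r$.} For every voltage $h$, \eqref{Eq:Key} gives
\begin{equation}\label{Eq:r}
\int\alpha(u)\Big(\int hr_u\,d\mu\Big)^2du\le4\int\alpha T_x\,|\cG(h\bar G_x)|^2\lesssim\theta^2\int h^2T_x\,d\mu\;.
\end{equation}
Write $\Phi(w,w')=\sum_i\varphi_i(w)\varphi_i(w')$ with real $\varphi_i$, so that $\sum_i\varphi_i^2\le\theta^2$ on $S_t$. Taking $h=\varphi_i/q$ and summing over $i$, we find
$$\int\alpha(u)\langle\omega r_u,\Phi\omega r_u\rangle\,du\lesssim\theta^4\;.$$
For $|\lambda|<1$ we have $(1-\lambda)^{-1}\le1+\theta+2\theta^{-1}\lambda^2(1-\lambda)^{-1}$. Applied to $P$, this gives
$$X(r)\le(1+\theta)\int\omega r^2+2\theta^{-1}\langle\omega r,\Phi\omega r\rangle\;.$$
Now define
$$I_0:=4\iint\alpha(u)p(w)\,T(x,u)T(u,w)T(w,x)\,du\,dw\;,\qquad I_1:=4\iint\alpha(u)p(w)\,r_u(w)^2\,du\,dw\;.$$
Then $I_1\le4I_0$, and $I_0\lesssim\int\alpha T_x\Phi_x\lesssim\theta^2$. We also have $\omega=4p(1+O(\theta))$ and $X(r+r')\le(1+\theta)X(r)+2\theta^{-1}X(r')$. Together with~\eqref{Eq:rprime}, these bounds show that the last term of~\eqref{Eq:dPhi} is at most $(I_1+C\theta^3)\,dt$.

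\emph{Conclusion.} The drift of $\Lambda(x)$ is $-J(x)+2I_0+I_1+O(\theta^3)$, where the term containing $v$ is bounded by~\eqref{Eq:fBounds} as before. The drift of $\Psi(x)$ is therefore at most
$$3(-J+I_1)-2(-J+2I_0+I_1)+C\theta^3=-J+I_1-4I_0+C\theta^3\le-J+C\theta^3\;.$$
The coefficient of $d\xi_t(u)$ in $d\Psi(x)$ is
$$\int p\,(6f-16T_x)\,r_u+3\int fr_u'\,d\mu\;.$$
The first term contributes $O(\theta^6)$ to the bracket, by~\eqref{Eq:r} and~\eqref{Eq:fBounds}. So does the second, by~\eqref{Eq:rprime} and the inequality $(\int fr'_u\,d\mu)^2\le\cD(f)X(r_u')$.
\end{proof}

\subsection{Closing the estimates}\label{Sub:Close}

\begin{proof}[Proof of Proposition~\ref{Prop:Move}]
We apply~\eqref{Eq:BDG} on each time interval $[i,i+1]$, to the stopped martingales indexed by points of $S_i$. There are polynomially many intervals. We then integrate from $s(t)$ to $t$, starting from Lemma~\ref{Lem:Init}. This involves only $O(\log k)$ intervals. All the bounds below are uniform in $t$ and in $x,x'\in S_t$.

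\emph{The bound on $\Phi$.} The H\"older condition of~\eqref{Eq:BDG} holds for $\Psi$ because $\|(1-P)^{-1}\|\le\eta_*^{-1}$. Lemma~\ref{Lem:Psi} gives
\begin{equation}\label{Eq:PhiImproved}
\Phi(x,x)\big|_t+\int_{s(t)}^tJ(x)\,dt'\prec\theta^3\;.
\end{equation}
The bracket of $G(x,x')$ grows at rate at most $(J(x)J(x'))^{1/2}$. Hence the martingale part of $G(x,x')$ varies by $\prec\theta^{3/2}$ on $[s(t),t]$.

\emph{The bound on $K$.} By~\eqref{Eq:SDE},
$$dK=\int K^u\,d\xi_t(u)+\big(K\alpha K+2G\circ GvG\big)dt\;,\qquad K^u(w,w'):=-2G(w,w')G(w,u)G(u,w')\;.$$
We have $\|K\alpha K\|_b\le\|K\|_b^2\le\theta$. By~\eqref{Eq:Ward}, $\int|G_w|\,|(GvG)_w|\,b\lesssim\theta$ for $w\in S_t$, so Schur's test gives $\|G\circ GvG\|_b\lesssim\theta$. For a test function $\varphi$, \eqref{Eq:Key} gives
$$\iint\alpha(u)b(w)\big|K^u(b\varphi)(w)\big|^2du\,dw\lesssim\theta^2\iint b(w)T(w,w')|\varphi(w')|^2b(w')\,dw\,dw'\lesssim\theta^2\int b|\varphi|^2\;.$$
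Let $\mathcal M$ be the martingale part of $b^{1/2}Kb^{1/2}$ on a unit interval. We have shown that its operator bracket $[\mathcal M^*,\mathcal M]$ has norm $O(\theta^2)$. Its trace is at most $k^C$. The same holds for $[\mathcal M,\mathcal M^*]$, because the kernels are symmetric. For $\rho\ge2$, the non-commutative Burkholder--Gundy inequality~\cite{PX97} and Doob's inequality give, for the Schatten norm of order $\rho$,
$$\E\sup_t\|\mathcal M_t\|_\rho^\rho\le C_\rho\,\E\operatorname{tr}\big([\mathcal M^*,\mathcal M]^{\rho/2}+[\mathcal M,\mathcal M^*]^{\rho/2}\big)\le C'_\rho\,k^C\theta^{\rho-2}\;.$$
Since $\rho$ is arbitrary, $\sup_t\|\mathcal M_t\|\prec\theta$. Altogether $\|K\|_{b_t}\prec\theta$.

\emph{The bounds on $R$ and $G$.} For functions $h$ on $\{(t,x):x\in S_t\}$, define
$$\cK h(t,x):=\int_{s(t)}^t\int K(x,u)\alpha(u)h(t',u)\,du\,dt'\;,$$
with $K$ and $\alpha$ evaluated at time $t'$. The term $i\dot\eta\un_B$ contributes $O(\theta^{3/2})$ to the drift in~\eqref{Eq:SDE}, by~\eqref{Eq:Ward}. Therefore
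$$R=\cK R+\mathcal E\;,\qquad\sup|\mathcal E|\prec\theta^{3/2}\;.$$
Let $\|h\|_*:=\sup_t\|b_t^{1/2}h(t,\cdot)\|_{L^2}$. By~\eqref{Eq:Ward}, \eqref{Eq:Weights} and~\eqref{Eq:Boot},
$$\|\cK h\|_\infty\lesssim\|h\|_\infty\log k\;,\qquad\|\cK h\|_*\lesssim\theta^{1/2}\|h\|_*\log k\;,\qquad\|\cK h\|_\infty\lesssim\|h\|_*\log k\;.$$
Moreover $\|R\|_*\lesssim L=\theta^{-200}$. In the identity
$$R=\sum_{i=0}^{404}\cK^i\mathcal E+\cK^{405}R$$
the sum is $\prec\theta^{3/2}$ and the last term is $\prec\theta^2$. Thus $|R(x)|\prec\theta^{3/2}$. It follows that $|v|\prec\theta^{3/2}\beta$, and integrating~\eqref{Eq:SDE} gives
$$\big(|G(x,x')|-n(x-x')\big)_+\prec\theta^{3/2}\;.$$

\emph{The point $y$.} The drift of $\Gamma$ is $\Im\int vG_y^2=O(\theta\Gamma)$. Its bracket grows at rate at most
$$\int\alpha T_y^2\lesssim\int n^4+\theta\Gamma\int\alpha T_y\lesssim\theta\Gamma^2\;.$$
Consequently
\begin{equation}\label{Eq:Gamma}
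\log\Gamma\text{ varies by }\prec\theta^{1/2}\text{ on every time interval of length }O(\log k)\;.
\end{equation}
The drift of $G(x,y)$ is $O(\theta\Gamma^{1/2})$. Its bracket grows at rate
$$\int\alpha T_xT_y\lesssim\theta^2\Gamma+\int n^4+\theta\Gamma\int n^2\lesssim\theta^2\Gamma\;.$$
On each unit interval, we divide by the initial value of $\Gamma^{1/2}$ and stop if $\Gamma$ doubles. Then~\eqref{Eq:BDG} and~\eqref{Eq:Gamma} give $(|G(x,y)|-n(x-y))_+\prec\theta\Gamma^{1/2}$.

All five bounds in~\eqref{Eq:Boot} have been improved, so with overwhelming probability the flow is never stopped. Apply~\eqref{Eq:Gamma} on $[t_1,t_1+t_*]$, for $\bar a$ and for $\bar a'$. The two flows have the same Green function at time $t_1$, and the proposition follows.
\end{proof}

\subsection{Sending the absorber to infinity}\label{Sub:Green}

It remains to remove the damping $\eta_*$. We use the weak $L^1$ estimate of~\cite[Lemma~3.1]{AENSS06}: there is a universal $C$ such that, for every maximally dissipative operator $\mathcal A$ and all Hilbert--Schmidt operators $M_1,M_2$,
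\begin{equation}\label{Eq:Weak}
\big|\{E:\|M_1(\mathcal A-E+i0)^{-1}M_2\|_{\rm HS}>\lambda\}\big|\le C\lambda^{-1}\|M_1\|_{\rm HS}\|M_2\|_{\rm HS}\;.
\end{equation}

\begin{lemma}\label{Lem:Wegner}
For every $D>0$ one can choose $D'$ so that the following holds. For every absorber $\bar a$, every $|y|\le L$ and every $\upsilon\in(0,1]$, outside a set of $dE\otimes\P$-measure $O(k^{-D})$,
$$\big|q[\bar a,\eta_*](y)-q[\bar a,0](y)\big|\lesssim k^{-1}q[\bar a,\eta_*](y)^{1/2}\;.$$
\end{lemma}

\begin{proof}
Let $G=G[\bar a,0]$, and let $\hat G$ be the same resolvent at the spectral parameter $i$. By~\eqref{Eq:Apriori} with $O=\R^2$, with overwhelming probability $\|\un_B\hat G\|_{\rm HS}$ and $\|\hat G_y\|_{L^2}$ are at most $k^{C_1}$, for a constant $C_1$ independent of $D'$. We have
$$G=\hat G+(z-i)\hat G^2+(z-i)^2\hat GG\hat G\;.$$
Apply~\eqref{Eq:Weak} to the last term, with $\mathcal A=-\cH_{\bar a}+\bar am+i\upsilon$. This gives $\|G_y\|_{L^2(B)}\lesssim k^{2C_1+D}$ outside a set of energies of measure $O(k^{-D})$.

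By the resolvent identity and~\eqref{Eq:Ward}, the difference in the statement is at most $\eta_*^{1/2}\|G_y\|_{L^2(B)}\,q[\bar a,\eta_*](y)^{1/2}$. It suffices to take $D'=2(2C_1+D+1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Th:Green}]
By stationarity in $x_2$, we may take $y=(L_0,0)$. Let $L_j:=1.01^jL_0$. Let $\bar a_j$ be a $\frac12$-Lipschitz profile equal to $1$ on $B((L_j,0),L_j/100)$ and supported in $B((L_j,0),L_j/50)$. Set $q_j:=q[\bar a_j,0](y)$.

The point $y$ is deep for $\bar a_0$, so $q_0=\frac14+O(L_0^{-1/2})$. Both $\bar a_j$ and $\bar a_{j+1}$ are absorbers at scale $L=L_j$, where $\theta^{1/3}=L_j^{-1/600}$. Proposition~\ref{Prop:Move} and Lemma~\ref{Lem:Wegner} give
$$\Big|\log\frac{1+q_{j+1}}{1+q_j}\Big|\le L_j^{-1/600}$$
outside a set of measure $O(L_j^{-D})$, uniformly in $\upsilon$. Both bounds are summable in $j$. For fixed $z$, Lemma~\ref{Lem:Kernel} shows that $q_j\to\Im G_z(y,y)$ in probability, and the theorem follows.
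\end{proof}

\section{Identification of the spectral type}\label{Sec:Type}

We begin with unique continuation. The argument is classical in the plane~\cite{Ale12}, and it was applied to the Anderson Hamiltonian by Moench~\cite{Moe25}.

\begin{lemma}\label{Lem:UC}
Let $O$ be a disc and let $V$ be real and bounded. A real solution of $(\cL_0+V)u=0$ in $O$ either vanishes identically or is non-zero almost everywhere.
\end{lemma}

\begin{proof}
The function $w=e^Yu$ solves the symmetric equation
$$-\operatorname{div}(e^{-2Y}\nabla w)+(\operatorname{div}\mathbf b+b_1)w=0\;,$$
with bounded $\mathbf b$ and $b_1$. On a small enough disc the associated form is coercive. By scaling and the $L^\infty$ estimate for equations in divergence form, the solution $w_0$ with boundary value $1$ is then uniformly close to $1$. The ratio $w/w_0$ solves $\operatorname{div}(e^{-2Y}w_0^2\nabla(w/w_0))=0$. Any solution of such an equation in a disc is a harmonic function composed with a quasiconformal homeomorphism~\cite[Ch.~16]{AIM09}. These homeomorphisms and their inverses preserve null sets. This proves the alternative on small discs, and connectedness extends it to $O$.
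\end{proof}

Let $O$ be a disc of integer radius centred at the origin. Consider the operator $A_O(z):=\un_O(\cH-z)^{-1}\un_O$ on $L^2(O)$. By Lemma~\ref{Lem:Kernel}, $M:=\un_O(\cH-i)^{-1}$ is Hilbert--Schmidt, and
$$A_O(z)=M\un_O+(z-i)MM^*+(z^2+1)M(\cH-z)^{-1}M^*\;.$$
The resolvent of a self-adjoint operator, placed between Hilbert--Schmidt operators, has boundary values in Hilbert--Schmidt norm almost everywhere~\cite[\S6.1]{Yaf92}. Hence, for almost every $E$, the limits $A_O(E+i0)$ exist almost surely for all $O$.

We write $A=A_O(E+i0)$. This operator is compact, $\Im A\ge0$, and $\Re A$ and $\Im A$ preserve real functions. By~\eqref{Eq:Cacc}, $u=Af$ solves $(\cL_0-Fx_1-E)u=f$ in $O$.

\begin{lemma}\label{Lem:Positive}
For almost every $E$, almost surely $\Im A\ne0$.
\end{lemma}

\begin{proof}
Suppose that $\Im A=0$. Let $O'\supset O$ and $A':=A_{O'}(E+i0)$. Since $\Im A'\ge0$, we have $\un_O\Im A'=0$. For real $f$, the function $(\Im A')f$ solves the homogeneous equation in $O'$ and vanishes on $O$. By Lemma~\ref{Lem:UC}, $\Im A'=0$.

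By~\eqref{Eq:Apriori}, the kernels $\Im G_{E+i\upsilon}$ are locally equicontinuous as $\upsilon\downarrow0$. Therefore $\Im G_{E+i\upsilon}(y,y)\to0$ for every $y$. By Theorem~\ref{Th:Green} and Fatou's lemma, the set of $(E,\xi)$ with $E\in I$ for which this happens has measure at most $Cy_1^{-D}$. We conclude by letting $y_1\to\infty$.
\end{proof}

\begin{proposition}\label{Prop:NoRes}
For almost every $E$, almost surely $1+tA$ is invertible for every $t\in\R$.
\end{proposition}

\begin{proof}
Fix $E$ as in Lemma~\ref{Lem:Positive}, and an integer $t_0$. Let $\mathcal B$ be the set of $\xi$ for which $A$ exists and $1+tA$ has a kernel for some $|t|\le t_0$. We must show that $\P(\mathcal B)=0$. Enumerate the monomials, starting with $1$, and let $\mathcal V_N$ be the real span of the restrictions to $O$ of the first $N$ of them.

Fix $\xi$ such that $\Im A\ne0$, and a real $s\ne0$ in the range of $\Im A$. Call a real bounded $v$ \emph{resonant} if $\psi+A(v\psi)=0$ for some $\psi\ne0$. In that case $\Im\langle v\psi,A(v\psi)\rangle=0$, so $(\Im A)(v\psi)=0$. We may thus take $\psi$ real and normalised, and $(v,\psi)$ is a zero of
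$$\mathcal F(v,\psi):=\big(\psi+(\Re A)(v\psi),\ \langle s,v\psi\rangle,\ \|\psi\|^2-1\big)\in L^2(O;\R)\times\R^2\;.$$
Moreover $\psi$ solves $(\cL_0-Fx_1-E+v)\psi=0$, so $\psi\ne0$ almost everywhere by Lemma~\ref{Lem:UC}.

We claim that the differential of $\mathcal F$ at such a point has dense range when $v$ is varied among polynomials. Its first two components are
$$\big(\dot\psi+(\Re A)h,\ \langle s,h\rangle\big)\;,\qquad h:=\psi\dot v+v\dot\psi\;.$$
The products $\psi\dot v$ are dense in $L^2(O;\R)$, so $\dot\psi$ and $h$ can be chosen independently, up to an arbitrarily small error. Since $s\ne0$, the first two components have dense range. The direction $(\dot v,\dot\psi)=(0,\psi)$ gives $(0,0,2)$, and the claim follows.

The partial differential in $\psi$ is Fredholm of index $-2$. Hence the differential is onto already on $\mathcal V_N\times L^2$, for $N$ large. Because $A$ is compact, the resonant pairs $(t\un_O,\psi)$ with $|t|\le t_0$ and $\psi$ real and normalised form a compact set. One $N$ therefore works for all of them. Near this set, the zeros of $\mathcal F$ in $\mathcal V_N\times L^2$ form a manifold of dimension $N-2$. By compactness again, if $v\in\mathcal V_N$ is small and $v+t\un_O$ is resonant with $|t|\le t_0$, then the corresponding pair lies on this manifold. Such $v$ lie in the smooth image of a manifold of dimension $N-1$, so they form a Lebesgue null set.

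By~\eqref{Eq:Shift} and the resolvent identity, $A(\xi)=(1+A(\xi)v)A(\xi+v)$ for almost every $(\xi,v)$. For such pairs, if $\xi+v\in\mathcal B$ then $v+t\un_O$ is resonant for some $|t|\le t_0$. We have thus shown that for almost every $\xi$ there is $N$ such that
\begin{equation}\label{Eq:Null}
\{v\in\mathcal V_N:\xi+v\in\mathcal B\}\text{ is null in a neighbourhood of }0\;.
\end{equation}
Fix $N$, and decompose $\xi$ into its Gaussian component in $\mathcal V_N$ and an independent remainder. In each fibre, the points of $\mathcal B$ that satisfy~\eqref{Eq:Null} are covered by countably many open sets in which $\mathcal B$ is null. By Fubini's theorem they have probability zero. Taking the union over $N$ gives $\P(\mathcal B)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Th:AC}]
The convergence was proved in Proposition~\ref{Prop:SA}. By Lemma~\ref{Lem:Positive} and Fubini's theorem, almost surely the spectrum contains almost every real number. It is therefore equal to $\R$.

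Fix $O$ and a unit vector $\varphi\in L^2(O)$. Fix also $\xi$ such that the conclusion of Proposition~\ref{Prop:NoRes} holds for almost every $E$. Let $\sigma_t$ be the spectral measure of $\varphi$ for $\cH-t\un_O$. Let $\mathfrak c(dt):=dt/(\pi(1+t^2))$ and $\bar\sigma:=\int\sigma_t\,\mathfrak c(dt)$. For $\Im z>0$ and $\Im\zeta\ge0$, set
$$h_z(\zeta):=\langle\varphi,(\cH-\zeta\un_O-z)^{-1}\varphi\rangle=\langle\varphi,(1-\zeta A_O(z))^{-1}A_O(z)\varphi\rangle\;.$$
This is a bounded holomorphic function of $\zeta$, with $\Im h_z\ge0$ and $|h_z(\zeta)|\le1/\Im\zeta$. By Poisson's formula, the Stieltjes transform of $\bar\sigma$ is $h_z(i)$, which is bounded by $1$. Thus $\bar\sigma$ is absolutely continuous, with density $\pi^{-1}\Im h_{E+i0}(i)$.

For almost every $E$, the operator $1-\zeta A$ is invertible whenever $\Im\zeta\ge0$. For $\Im\zeta>0$ this follows from $\Im A\ge0$, and for real $\zeta$ it is Proposition~\ref{Prop:NoRes}. Hence $h_{E+i0}$ is a Herglotz function which is holomorphic across the real axis. Its representing measure has no singular part, and the bound $1/\Im\zeta$ excludes a linear term. Therefore
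$$\Im h_{E+i0}(i)=\int\Im h_{E+i0}(t)\,\mathfrak c(dt)\;.$$
Now $\pi^{-1}\Im h_{E+i0}(t)$ is the density of the absolutely continuous part of $\sigma_t$. These parts thus account for the whole mass of $\bar\sigma$, and $\sigma_t$ is absolutely continuous for almost every $t$.

By Fubini's theorem there is a deterministic $t$ for which this holds almost surely. The laws of $\xi-t\un_O$ and $\xi$ are equivalent. By~\eqref{Eq:Shift}, the spectral measure of $\varphi$ for $\cH$ is therefore almost surely absolutely continuous. Letting $\varphi$ range over a countable dense set of compactly supported functions completes the proof.
\end{proof}

\end{document}
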